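\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\demo}{\noindent{\it \small Proof. }}
\newcommand{\fin}{\hfill$\square$\medskip}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title[Floer homology and the contact boundary]
{Floer homology is not determined by the contact boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finitely many simply connected Weinstein domains of dimension at least six, all of the same almost symplectic type, can be enlarged so that their boundaries become contactomorphic, with no change in their topology or in their Floer homology. It follows that the vanishing of Floer homology depends on the filling: one contact manifold can bound a Stein domain with zero Floer homology and a diffeomorphic Stein domain containing a closed exact Lagrangian. Other applications concern Stein fillings of spheres, Rabinowitz Floer homology and products.
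\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Liouville domain, that is, a compact symplectic manifold with boundary of restricted contact type. Its Floer homology $FH_*(M)$, also called symplectic homology, was introduced by Viterbo \cite{V}. It is computed by a complex generated by the critical points of a Morse function on $M$ and the closed characteristics on $\partial M$. The generators therefore depend only on the smooth manifold $M$ and on the contact form along its boundary. This paper is about whether the same is true of the homology.

With coefficients in a field $FH_*(M)$ is a ring, whose unit is the image of the fundamental class of $(M,\partial M)$. Viterbo's Strong Algebraic Weinstein Conjecture (SAWC) for $M$ is thus the condition $FH_*(M)=0$. It forces closed characteristics on $\partial M$ and forbids closed exact Lagrangians in $M$ \cite{V}. Oancea's K\"unneth formula \cite{O} shows that this condition passes from $M$ to any product $M\times N$. In particular it holds for $D^2\times N$ and for subcritical Stein domains.

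For these domains, and for many others, vanishing is known to be a property of the boundary alone.

\medskip
\noindent{\bf Theorem (Seidel--Smith \cite{Se}, Zhou \cite{Z1,Z2}).}
{\it Every Liouville filling of the standard contact sphere, and more generally of $\partial(D^2\times N)$, has vanishing Floer homology. For an asymptotically dynamically convex contact manifold, vanishing holds either for all or for none of the Liouville fillings with $c_1=0$ and $\pi_1$-injective boundary.}
\medskip

Related results say that the boundary restricts the topology of a filling \cite{McD,OV,L1} and, under index assumptions, determines its Rabinowitz Floer homology \cite{CFO}. We know of no earlier example of a contact manifold with two Liouville fillings of which exactly one has vanishing Floer homology.

Our main result shows that having the same boundary imposes no relation at all between the Floer homologies of two domains. We call two domains {\it almost symplectomorphic} if some diffeomorphism identifies their symplectic forms up to a homotopy of nondegenerate $2$-forms. We write $\W(M)$ for the category of twisted complexes over the wrapped Fukaya category. All domains are connected.

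\medskip
\noindent{\bf Theorem A.}
{\it Let $V_1,\dots,V_k$ be simply connected, pairwise almost symplectomorphic Weinstein domains of dimension $2n\ge6$. There are Weinstein domains $M_i=V_i\cup F_i$ with the following properties.
\begin{enumerate}
\item[(a)] Each $F_i$ is a Weinstein cobordism diffeomorphic to $\partial V_i\times[0,1]$.
\item[(b)] For every field of coefficients there is a ring isomorphism $FH_*(M_i)\simeq FH_*(V_i)$ and an equivalence $\W(M_i)\simeq\W(V_i)$.
\item[(c)] The boundaries $\partial M_1,\dots,\partial M_k$ are contactomorphic.
\end{enumerate}}
\medskip

Weinstein domains can be deformed to Stein domains \cite{CE}, so the $M_i$ are Stein fillings of one contact manifold. If we give up (a), the topological hypotheses are not needed.

\medskip
\noindent{\bf Theorem B.}
{\it Let $V_1,\dots,V_k$ be arbitrary Weinstein domains of dimension $2n\ge6$. There is a closed contact manifold with pairwise almost symplectomorphic Stein fillings $M_1,\dots,M_k$ such that $M_i$ contains $V_i$ as a Liouville subdomain and $FH_*(M_i)\simeq FH_*(V_i)$ as rings, over every field.

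In particular, for every closed connected manifold $Q$ of dimension $n\ge3$ there is a contact manifold with two almost symplectomorphic Stein fillings, such that the first has $FH_*=0$ with integer coefficients and the second contains $Q$ as an exact Lagrangian.}
\medskip

Thus the SAWC is not a property of the boundary, even when the topology of the filling is fixed. This already happens on spheres.

\medskip
\noindent{\bf Theorem C.}
{\it For $n\ge4$ and every $k$ there is a contact structure on $S^{2n-1}$ with $k$ Stein fillings, all diffeomorphic to the ball, whose Floer homology rings over $\ZZ/2$ are pairwise non-isomorphic. One of these rings is zero.}
\medskip

Section~\ref{prelim} collects the definitions and the known results that we use. Theorem A is proved in Section~\ref{proofA}. Section~\ref{appli} contains the proofs of Theorems B and C and two further applications.

\medskip

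The closest earlier work is that of Lazarev \cite{L2,L3}. He presents two contact manifolds as surgeries on Legendrian spheres $K_0$ and $K_1$ in a third one, and performs both surgeries. This gives enlargements satisfying (a) and (c); see \cite{SVW} for an analogue for Legendrian links in dimension three. We use this idea, as well as his device of making a Legendrian loose by passing it over an auxiliary handle. Floer theory of subdomains is controlled through cocores, as in \cite{GPS,LS}.

The difficulty is (b). The handle added to each domain comes from the other domain, and it may bring Floer homology with it. A handle attached along a loose sphere would be harmless, but loose spheres cannot suffice: the enlargement of the standard ball would again be the standard ball, and the theorem of Seidel and Smith would apply. Our attaching spheres become loose only after {\it one further} handle is attached. This is enough to leave Floer homology unchanged, and it can be arranged for $K_0$ and $K_1$ at the same time. The reason is Lemma~\ref{pushoff}: a loose Legendrian has a loose chart that its push-off crosses in a single flat disc. Such a chart can be shrunk towards a point without crossing the push-off.

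The method needs $2n\ge6$ and a finite collection of domains. We do not treat dimension four, nor infinite collections.

\section{Handles, surgery and loose Legendrians}\label{prelim}

Throughout the paper $n\ge3$. We follow \cite{CE} for Weinstein domains and cobordisms. A handle of index $n$ is called {\it critical}. Its cocore is a Lagrangian disc, bounded by the Legendrian belt sphere. Legendrian spheres are always parameterized.

Let $Y$ be a contact manifold of dimension $2n-1$ and $K\subset Y$ a Legendrian sphere. We write $Y[-K]$ for the upper end of the cobordism obtained by attaching a critical handle along $K$, and $Y[+K]$ for the contact $(+1)$-surgery along $K$ \cite{Av,CMP}. Both are performed in an arbitrarily small neighbourhood of $K$, and they depend only on $(Y,K)$ up to contactomorphism. Each contains a {\it dual} Legendrian sphere, smoothly isotopic to a meridian of $K$, and the opposite surgery along the dual sphere gives back $(Y,K)$. In $Y[-K]$ the dual sphere is the belt sphere. Surgeries along disjoint spheres commute.

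\medskip

We give $\RR^3$ the contact form $dz-y\,dx$ and $\RR^{2n-1}=\RR^3\times T^*\RR^{n-2}$ the form $dz-y\,dx-p\,dq$. Let $Q_R=[-R,R]^{2n-1}$. A {\it zigzag} is a properly embedded Legendrian line $Z\subset\RR^3$ whose front is shaped like the letter Z: it is embedded, has two cusps, and is horizontal at both ends. A {\it loose chart} for a connected Legendrian $K\subset Y$ is a contact embedding of $Q_R$ into $Y$ which pulls $K$ back to $Z\times\RR^{n-2}$, with $R$ large enough in terms of $Z$. If such a chart exists, $K$ is {\it loose}.

A loose Legendrian has loose charts for every $Z$ and every large $R$. Murphy \cite[\S4]{Mu} proves that the factor $T^*\RR^{n-2}$ can be taken arbitrarily large. For the factor $\RR^3$, any compact part of $(\RR^3,Z)$ embeds into a given cube with a stabilized arc, by scaling and by uniqueness of stabilization. The conformal factor of this embedding is absorbed by rescaling $p$.

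We use the following flexibility results.

\begin{enumerate}
\item[(H1)] Every formal Legendrian embedding of a sphere is formally isotopic to a loose Legendrian embedding. Formally isotopic loose Legendrian embeddings are Legendrian isotopic (\cite{Mu}, \cite[Ch.~7]{CE}).
\item[(H2)] A Legendrian sphere which meets the belt sphere of a handle of index $n-1$ transversally and in a single point is loose \cite[\S2]{CM}.
\item[(H3)] Every Weinstein domain $V$ is almost symplectomorphic to a flexible one $V^{\rm flex}$, unique up to diffeomorphism and Weinstein homotopy \cite[Ch.~13--14]{CE}. Flexible means that the critical handles are attached along loose Legendrians.
\item[(H4)] Every Weinstein domain $V$ is Weinstein homotopic to the union of $V^{\rm flex}$ and a smoothly trivial Weinstein cobordism with two handles, of indices $n-1$ and $n$ \cite{L2}.
\end{enumerate}

We also use the following facts from Floer theory, with coefficients in any field. Here $C$ is a Lagrangian disc with Legendrian boundary in $M$, and $HW(C;M)$ is its wrapped Floer homology. It vanishes if and only if $C$ is a zero object of $\W(M)$.

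\begin{enumerate}
\item[(F1)] $HW(C;M)$ is a unital ring and a unital module over $FH_*(M)$. If $M\subset M'$ is a Liouville subdomain and $C'$ is the extension of $C$ by the Liouville flow to $\partial M'$, there is a unital ring map $HW(C';M')\to HW(C;M)$ \cite{AS,R}.
\item[(F2)] Attaching a handle of index less than $n$ changes neither $FH_*(M)$ nor, if it is attached away from $\partial C$, the ring $HW(C;M)$ \cite{Ci,McL,Ir,GPS}. This applies to the $1$-handle of a boundary connected sum $M\natural M'$.
\item[(F3)] A flexible Weinstein domain has $FH_*=0$ \cite{BEE,MS}.
\item[(F4)] If $M$ is obtained from a Weinstein domain $V$ by attaching a Weinstein cobordism, then $\W(V)$ is equivalent to the quotient of $\W(M)$ by the cocores of the critical handles of the cobordism \cite{GPS}.
\item[(F5)] For a Weinstein domain $M$, the ring $FH_*(M)$ is isomorphic to the Hochschild cohomology of $\W(M)$ \cite{G,CDGG}.
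\end{enumerate}

\section{Proof of Theorem A}\label{proofA}

The proof has four parts. In Part I we define a class of cobordisms which do not change Floer homology. Part II gives a local model. In Part III we use it to construct two such cobordisms with the same upper end. Part IV deduces the theorem.

\medskip

I. {\it Negligible cobordisms.}

\begin{defi}\label{negl}
Let $F$ be a Weinstein cobordism which consists of a handle of index $n-1$, followed by a critical handle attached along a sphere $L$ in the middle level $Y'$. We call $F$ {\rm negligible} if
\begin{enumerate}
\item[(i)] $F$ is diffeomorphic to a product;
\item[(ii)] there is a Legendrian sphere $a\subset Y'$, disjoint from $L$, such that $Y'[-a]$ is simply connected and $L$ is loose and null-homotopic in $Y'[-a]$.
\end{enumerate}
\end{defi}

The definition does not refer to any filling of the lower end of $F$.

\begin{prop}\label{invisible}
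Let $V$ be a Weinstein domain and $M=V\cup F$ with $F$ negligible. Then $\W(M)\simeq\W(V)$ and $FH_*(M)\simeq FH_*(V)$ as rings.
\end{prop}

\demo Let $V'$ be the union of $V$ and the first handle, so that $M=V'\cup H_L$. Let $C$ be the cocore of $H_L$. Attach a further handle along $a$ and put
$$M^+=M\cup H_a=(V'\cup H_a)\cup H_L.$$

In a simply connected manifold of dimension $2n-1\ge5$, homotopic embeddings of $S^{n-1}$ are isotopic \cite{Ha}. Hence $L$ is smoothly isotopic in $Y'[-a]$ to a sphere in a Darboux ball. The formal Legendrian structure can be carried along this isotopy. By (H1), $L$ is Legendrian isotopic to a sphere which lies in that ball and is loose there.

It follows that $M^+$ is Weinstein homotopic to $(V'\cup H_a)\natural G$, where $G$ is a ball with one handle attached along a loose sphere, and $C$ corresponds to the cocore in $G$. By (F3) and (F1) we have $HW(C;G)=0$, so $HW(C;M^+)=0$ by (F2). The unital map of (F1) gives $HW(C;M)=0$. Thus $C$ is a zero object of $\W(M)$, and we conclude by (F4) and (F5).
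\fin

II. {\it The local model.} Let $\Delta=\{y=z=0,\ p=0\}\subset\RR^{2n-1}$. If $\Lambda\subset Y$ is a Legendrian, a {\it $\Lambda$-box} is the image of a cube $Q_R$ under a contact embedding which is defined near $Q_R$ and pulls $\Lambda$ back to $\Delta$.

\begin{defi}
Let $K$ and $\Lambda$ be disjoint Legendrians. We say that $K$ is {\rm loose along} $\Lambda$ if some $\Lambda$-box contains a loose chart for $K$.
\end{defi}

The chart is allowed to meet $\Lambda$. This condition is therefore weaker than looseness in the complement of $\Lambda$.

\begin{lem}\label{pushoff}
Let $K\subset Y$ be a closed loose Legendrian and $K'$ a small Reeb push-off of $K$. After a Legendrian isotopy of $K'$ in $Y\setminus K$, the Legendrian $K$ is loose along $K'$.
\end{lem}

\demo We first choose a zigzag. Let $f:[0,1]\to\RR$ be continuous and smooth on $(0,1)$, with a nondegenerate maximum at $y_0$ and no other critical point, such that
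$$f(0)<0,\qquad f(1)=0,\qquad h:=\int_0^1f>0.$$
Put $g(y)=yf(y)+\int_y^1f$, so that $g'=yf'$. Let $Z$ be the union of the ray $\{x\le f(0),\ y=0,\ z=h\}$, the Legendrian arc $y\mapsto(f(y),y,g(y))$, and the images of both under $(x,y,z)\mapsto(-x,y,-z)$. We choose $f$ near $0$ and $1$ so that $Z$ is smooth. Then $Z$ is a zigzag, with cusps at $y=y_0$. The function $g$ increases on $[0,y_0]$ from the value $h$, and $f>0$ on $[y_0,1)$. Hence
\begin{equation}\label{fg}
y<1,\quad f(y)\le0\qquad\Longrightarrow\qquad g(y)\ge h.
\end{equation}

We claim that
\begin{equation}\label{translate}
Z\cap\big(Z+(u,0,v)\big)=\emptyset\qquad\text{for } u\le0,\quad 0<v\le h.
\end{equation}
Indeed, two points of $Z$ with $y=0$ have heights which differ by $0$ or $\pm2h$. Two distinct points of $Z$ with the same $y>0$ have $y<1$ and differ by $\pm(2f(y),0,2g(y))$, where $g(y)>0$. If this vector were $(u,0,v)$, we would have $f(y)\le0$, and then $v\ge2h$ by (\ref{fg}). This proves the claim.

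Since $K$ has loose charts of every size, it suffices to construct a compactly supported isotopy in $\RR^{2n-1}$ for
$$K=Z\times\RR^{n-2},\qquad K'=\big(Z+(0,0,\epsilon)\big)\times\RR^{n-2},$$
with support bounded independently of the small number $\epsilon>0$. Here we use that small push-offs for different contact forms are isotopic in $Y\setminus K$.

Fix $R$ such that $Q_R$ is a loose chart, and take $\ell>R+1+\max|f|$. For $s\in[0,1]$ let $Z_s$ be the translate of $Z$ by $(-s\ell,\,0,\,\epsilon+s(h-\epsilon))$. Far out on its two rays, we bend the front of $Z_s$ down to the front of $Z_0$, keeping it strictly above that of $Z$. By (\ref{translate}) we obtain a compactly supported Legendrian isotopy $Z_s$ in $\RR^3\setminus Z$. Over $|x|\le R+1$, the curve $Z_1$ is the line $y=z=0$.

Let $\chi:\RR^{n-2}\to[0,1]$ be smooth, compactly supported and equal to $1$ near $[-R,R]^{n-2}$. Let $K'_s$ be the Legendrian whose front over each $q$ is the front of $Z_{s\chi(q)}$. It is disjoint from $K$, because this holds over each $q$. Near $Q_R$ we have $K'_1=\Delta$. So $Q_R$ is both a $K'_1$-box and a loose chart for $K$.
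\fin

\begin{lem}\label{model}
There is a Legendrian sphere $U$ in the interior of $Q_1$, disjoint from $\Delta$, with the following properties. Let $K$ be the dual sphere in $Q_1[+U]$. Then, in the interior of $Q_1[+U]$:
\begin{enumerate}
\item[(i)] $\Delta$ has a loose chart, and $K$ is loose along $\Delta$;
\item[(ii)] there is an embedded $n$-sphere which meets each of $\Delta$ and $K$ transversally in one point.
\end{enumerate}
Moreover, if $Q_1$ is a $\Lambda$-box for a null-homologous Legendrian sphere $\Lambda\subset N$, then $[\Lambda]=\pm[K]$ in $H_{n-1}(N[+U])$.
\end{lem}

\demo Let $P$ be the contact boundary of $T^*S^{n-1}\times\CC$. It is obtained from the standard sphere by attaching one handle of index $n-1$, and it is the open book with page $T^*S^{n-1}$ and trivial monodromy. Let $K$ and $K'$ be the zero sections of two nearby pages. Then $K'$ is a Reeb push-off of $K$. Each of them meets the belt sphere $S^n$ transversally in one point, so each is loose by (H2).

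By Lemma~\ref{pushoff} and contact isotopy extension, $K$ is loose along $K'$. Choose a point $o\in K'$ outside the corresponding $K'$-box and outside the belt sphere. Choose a loose chart for $K'$ which misses $o$.

The manifold $P[-K]$ is the open book whose monodromy is one positive Dehn twist. This is the standard sphere $S^{2n-1}\subset\CC^n$ with the Milnor open book of $\sum z_j^2$, and $K'$ becomes the standard unknot $S^{2n-1}\cap\RR^n$ \cite{vK,CMP}. Let $U$ be the dual sphere of $K$, so that $P=S^{2n-1}[+U]$.

The Cayley transform identifies $(S^{2n-1}\setminus\{o\},\,K'\setminus\{o\})$ with $(\RR^{2n-1},\Delta)$. Thus $P\setminus\{o\}=\RR^{2n-1}[+U]$. The box, the chart and the $n$-sphere are compact, so they lie in the interior of $Q_R[+U]$ for large $R$. A contact dilation takes $Q_R$ into $Q_1$, which gives (i) and (ii).

Finally, $(N[+U],\Lambda)$ is the connected sum of the pairs $(N,\Lambda)$ and $(P,K')$, and $K'$ is homologous to $K$. This gives the last assertion.
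\fin

III. {\it Two negligible cobordisms with the same upper end.} We need one topological lemma.

\begin{lem}\label{formal}
Let $E$ be a connected Weinstein cobordism which is diffeomorphic to a product, and let $N$ be its upper end. The belt sphere $\Lambda\subset N$ of any critical handle of $E$ is formally Legendrian isotopic to the standard unknot.
\end{lem}

\demo We first note that any two proper embeddings $e:D^n\to N\times[0,1]$ with boundary in $N\times\{1\}$ are isotopic. Remove a small ball around $e(0)$, together with a thin tube which joins it to $N\times\{0\}$ and misses the disc. What remains is again a product, in which $e$ restricts to a concordance of codimension $n\ge3$. By Hudson's theorem \cite{Hu} this concordance is isotopic, relative to its lower end, to a product concordance. So $e$ is the standard disc in some half-ball chart centred on $N\times\{1\}$, and any two such discs are isotopic.

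Let $e_0$ be the cocore, and let $e_1$ be a Lagrangian disc in a collar of $N$ bounded by the standard unknot. Join them by a smooth isotopy $e_t$ of proper discs, tangent to the Liouville field along the boundary. Over $D^n\times[0,1]$ consider the bundle whose fibre at $(w,t)$ consists of the paths of injective linear maps $T_wD^n\to T_{e_t(w)}E$ which start at $de_t$ and end at a Lagrangian map. This fibre is equivalent to the homotopy fibre of the map $U(n)\to V_n(\RR^{2n})$ to the Stiefel manifold, so it is connected. Constant paths give a section over $D^n\times\{0,1\}$. Since $D^n$ is contractible, the section extends over $D^n\times[0,1]$.

Over $\partial D^n\times[0,1]$ we have the analogous Legendrian bundle, with fibre the homotopy fibre of $U(n-1)\to V_{n-1}(\RR^{2n-1})$. Adding the Liouville vector maps it to the previous bundle. This map is a fibrewise homotopy equivalence, because $U(n)$ and $V_n(\RR^{2n})$ fibre compatibly over $S^{2n-1}$ with fibres $U(n-1)$ and $V_{n-1}(\RR^{2n-1})$. Our section therefore deforms, relative to $t=0,1$, to a section of the Legendrian bundle. This is the required formal isotopy.
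\fin

\begin{prop}\label{main}
Let $E_0$ and $E_1$ be Weinstein cobordisms from simply connected contact manifolds $Y_0$ and $Y_1$ to the same contact manifold $N$. Assume that each $E_i$ is diffeomorphic to a product and has two handles, of indices $n-1$ and $n$. Then there are negligible cobordisms $F_0$ and $F_1$ from $Y_0$ and $Y_1$ to the same contact manifold $Y$.
\end{prop}

\demo Let $Y_i'$ be the middle level of $E_i$. It contains the belt sphere $b_i$ of the first handle and the attaching sphere $a_i$ of the second, and $a_i\cdot b_i=\pm1$. Let $\Lambda_i\subset N$ be the belt sphere of the second handle. Then $Y_i'=N[+\Lambda_i]$, with dual sphere $a_i$.

\medskip

a. {\it We make $\Lambda_0$ and $\Lambda_1$ equal.} By Lemma~\ref{formal} these spheres are null-homologous and formally isotopic. We can deform the formal isotopy to be a genuine Legendrian isotopy near one point of the sphere. After moving $\Lambda_1$ by a contact isotopy of $N$, we can assume that it is constant near that point. There is then a box $Q_1\subset N$ which all the spheres of the formal isotopy meet exactly in the fixed disc $\Delta\cap Q_1$.

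Let $U\subset Q_1$ be given by Lemma~\ref{model}, and put $N'=N[+U]$, with dual sphere $K$. In $N'$ the spheres $\Lambda_0$ and $\Lambda_1$ are still formally isotopic, and they are now loose. By (H1) there is a contactomorphism $\psi$ of $N'$, isotopic to the identity, which takes $\Lambda_1$ to $\Lambda_0$ as parameterized spheres. Put
$$\Lambda=\Lambda_0,\qquad K_0=K,\qquad K_1=\psi(K).$$
The spheres $K_0,K_1\subset N'\setminus\Lambda$ have the following properties.
\begin{enumerate}
\item[(P1)] The pair $(N'[-K_i],\Lambda)$ is contactomorphic to $(N,\Lambda_i)$, and the dual sphere of $K_i$ is null-homotopic in $N'[-K_i]$.
\item[(P2)] $K_i$ is loose along $\Lambda$.
\item[(P3)] There is an embedded $n$-sphere $S_i\subset N'$ which meets each of $\Lambda$ and $K_i$ transversally in one point.
\item[(P4)] In $N'$, the sphere $K_i$ is homotopic to $K$ and homologous to $\pm\Lambda$.
\end{enumerate}
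Each property involves only one of $K_0$ and $K_1$. All four therefore persist when we move $K_0$ and $K_1$ by separate Legendrian isotopies in $N'\setminus\Lambda$, {\it even if the two spheres cross each other}. The next two steps use this freedom.

\medskip

b. {\it We make each $K_i$ loose in the complement of the other.} Let $B_i$ be a $\Lambda$-box containing a loose chart for $K_i$. The contractions
$$(x,y,z,q,p)\longmapsto(sx,sy,s^2z,sq,sp),\qquad 0<s\le1,$$
are generated by a multiple of the contact Hamiltonian $2z-xy-q\cdot p$, which vanishes on $\Delta$. Cutting it off near $B_i$, we get a contact isotopy of $N'$ which preserves $\Lambda$ as a set and shrinks $B_i$ into any given neighbourhood of its centre $o_i\in\Lambda$. By {\it shrinking $B_i$} we mean applying this isotopy to $B_i$ and $K_i$, and leaving $K_{1-i}$ where it is. This moves $K_i$ by a Legendrian isotopy in $N'\setminus\Lambda$.

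After moving $B_1$ and $K_1$ by a small contact isotopy preserving $\Lambda$, we have $o_0\ne o_1$. Shrink both boxes until they are disjoint. Since $o_0\notin K_1$, we can shrink $B_0$ further until it misses $K_1$. Since $o_1\notin K_0$, we can then shrink $B_1$, by an isotopy supported away from $B_0$, until it misses $K_0$. We now have
\begin{equation}\label{boxes}
B_i\ \text{contains a loose chart for }K_i,\qquad B_i\cap K_{1-i}=\emptyset.
\end{equation}

\medskip

c. {\it We adjust a linking number.} Let $\Sigma=N'[+\Lambda]$. By (P3) a meridian of $\Lambda$ bounds in $N'\setminus\Lambda$, so the map $H_{n-1}(N'\setminus\Lambda)\to H_{n-1}(N')$ is injective. By (P4), $K_i$ is then homologous in $N'\setminus\Lambda$, up to sign, to any parallel copy of $\Lambda$. One such copy bounds a disc in $\Sigma$. Hence $K_0$ and $K_1$ are null-homologous in $\Sigma$, and they have a linking number there whenever they are disjoint. We claim that we can make them disjoint with
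\begin{equation}\label{link}
{\rm lk}_\Sigma(K_0,K_1)=1
\end{equation}
by an isotopy of $K_1$ supported in $\Omega=N'\setminus(\Lambda\cup B_0\cup B_1)$. Such an isotopy preserves (\ref{boxes}).

The set $\Omega$ is connected, so we can first move $K_1$ until it coincides with $K_0$ near some point of $\Omega$. Take a small box there which meets $K_0\cup K_1$ only in the flat disc $D$, and view it as a neighbourhood of the zero section in $J^1(D)$. Since $2(n-1)<2n-1$, a small perturbation in $\Omega$ makes $K_1$ disjoint from $K_0$ and equal in the box to the $1$-jet of a small negative constant $-\epsilon$.

Let $A$ be a compact submanifold of codimension zero near the centre of $D$. Choose a function $\varphi$ on $D$ which equals $-\epsilon$ near $\partial D$ and has its $1$-jet in the box, such that $0$ is a regular value, $\{\varphi\ge0\}=A$, and $\varphi|_A$ is Morse. The linear path from $-\epsilon$ to $\varphi$ defines a Legendrian isotopy of $K_1$. It crosses $K_0$ once for each critical point of $\varphi$ in $A$, with a sign given by the parity of the index. The linking number thus changes by $\pm\chi(A)$, where the sign does not depend on $A$. Since $\dim D\ge2$, the Euler characteristic $\chi(A)$ can be any integer. This proves the claim.

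\medskip

d. {\it We define the cobordisms.} The spheres $\Lambda$, $K_0$ and $K_1$ are now pairwise disjoint. Put
$$Y=N'[+\Lambda,\,-K_0,\,-K_1].$$
By (P1) we can identify
$$Y_i'=N'[+\Lambda,\,-K_i]=\Sigma[-K_i]$$
so that $a_i$ is the dual sphere of $\Lambda$. Let $L_i\subset Y_i'$ be the sphere $K_{1-i}$. Let $F_i$ consist of the first handle of $E_i$, followed by a critical handle along $L_i$. Its upper end is $Y_i'[-L_i]=Y$, for both $i=0$ and $i=1$.

\medskip

e. {\it We check that $F_i$ is negligible.} The sphere $L_i$ is disjoint from $a_i$, and
$$Y_i'[-a_i]=N'[-K_i]\simeq N$$
is simply connected. By (\ref{boxes}), $K_{1-i}$ has a loose chart disjoint from $K_i$, so $L_i$ is loose in $N'[-K_i]$.

Let $T$ be the trace of the surgery along $K_i$, a cobordism from $N'$ to $N'[-K_i]$. By (P4) the sphere $K_{1-i}$ is homotopic to $K_i$, so it is null-homotopic in $T$. Seen from its upper end, $T$ is obtained by attaching a handle along the dual sphere of $K_i$, which is null-homotopic by (P1). Hence $T$ retracts onto its upper end, and $L_i$ is null-homotopic in $N'[-K_i]$. This proves condition (ii) of Definition~\ref{negl}.

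For condition (i), let $m_i$ be a meridian of $K_i$. The sphere $K_{1-i}$ is null-homologous in $\Sigma$, so (\ref{link}) shows that it is homologous to $\pm m_i$ in $\Sigma\setminus K_i$. The sphere $S_i$ of (P3), punctured twice, is a homology in $N'\setminus(\Lambda\cup K_i)$ between $m_i$ and a meridian of $\Lambda$. The latter is isotopic to $a_i$ in $Y_i'$. Therefore $[L_i]=\pm[a_i]$ in $H_{n-1}(Y_i')$, and $L_i\cdot b_i=\pm1$. It follows that $H_*(F_i,Y_i)=0$.

The handles of $F_i$ have index at least $2$, and their duals have index at least $3$. So $F_i$ and $Y$ are simply connected. By the $h$-cobordism theorem $F_i$ is a product.
\fin

IV. {\it End of the proof.} We first treat two domains, which we call $V_0$ and $V_1$. The hypotheses of Proposition~\ref{main} are provided by Lazarev's construction \cite{L3}, which we recall. By (H3) and (H4) there is one flexible domain $W$ such that $V_i$ is Weinstein homotopic to $W\cup h_i\cup H_i$. Here $h_i$ and $H_i$ have indices $n-1$ and $n$, and their incidence number is $\pm1$. By general position the attaching spheres of the two pairs can be made disjoint, so we can form
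$$X=W\cup h_0\cup h_1\cup H_0\cup H_1.$$
Up to Weinstein homotopy $X=V_i\cup E_i$, where $E_i$ consists of $h_{1-i}$ and $H_{1-i}$. The boundary of a Weinstein domain of dimension at least $6$ has the same fundamental group as the domain. Hence $E_i$ is a simply connected $h$-cobordism, and so a product. Proposition~\ref{main} gives negligible cobordisms from $\partial V_0$ and $\partial V_1$ to the same contact manifold.

We now argue by induction on $k$. Suppose that $M_1,\dots,M_{k-1}$ are obtained from $V_1,\dots,V_{k-1}$ by attaching finitely many negligible cobordisms, and that they have the same boundary $Y$. The domain $M_1$ is simply connected and almost symplectomorphic to $V_k$. By the case of two domains there are negligible cobordisms $F$ from $Y$ and $F'$ from $\partial V_k$ with the same upper end. Attach $F$ to each of $M_1,\dots,M_{k-1}$, and attach $F'$ to $V_k$.

We obtain $k$ domains with the same boundary, which is (c). Each is built from the corresponding $V_i$ by attaching negligible cobordisms. Assertion (a) follows from Definition~\ref{negl}, and (b) from Proposition~\ref{invisible}.
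\fin

\section{Applications}\label{appli}

\subsection{Arbitrary domains and exact Lagrangians}
\ \smallskip

\noindent{\it \small Proof of Theorem B.}
Attach Weinstein $2$-handles to $V_i$ along isotropic circles which generate $\pi_1(\partial V_i)$. These handles are subcritical because $n\ge3$, and the resulting domain $V_i'$ is simply connected. Let $V_i''$ be the boundary connected sum of $V_i'$ with all the domains $(V_j')^{\rm flex}$, $j\ne i$.

The $V_i''$ are simply connected and pairwise almost symplectomorphic. Each $V_i''$ contains $V_i$, and $FH_*(V_i'')\simeq FH_*(V_i)$ by (F2) and (F3). Theorem A applied to the $V_i''$ gives the first assertion.

For the second, let $V_1$ be the standard ball and $V_2$ the disc cotangent bundle of $Q$. Then $M_2$ contains $Q$ as an exact Lagrangian, and $FH_*(M_1)$ vanishes over every field. By the universal coefficient theorem, $FH_*(M_1;\ZZ)$ is a torsion group on which every prime acts invertibly. It is therefore zero.
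\fin

\noindent{\bf Remark.} If $Q$ is simply connected, one can apply Theorem A directly to its disc cotangent bundle and the flexibilization of that bundle. Both fillings are then diffeomorphic to the disc cotangent bundle of $Q$.

\subsection{Stein fillings of spheres}
\ \smallskip

\noindent{\it \small Proof of Theorem C.}
For $n\ge4$, McLean \cite{McL} constructed infinitely many contractible Stein domains of dimension $2n$ whose Floer homology rings over $\ZZ/2$ have pairwise different finite numbers of idempotents. These domains have simply connected boundary, so they are diffeomorphic to the ball. Being contractible, they are almost symplectomorphic to the standard ball. Apply Theorem A to the standard ball and to $k-1$ of McLean's domains with nonzero Floer homology.
\fin

The Rabinowitz Floer homology $RFH_*(Y,M)$ and the positive Floer homology $FH_*^+(M)$ are generated by data on $Y=\partial M$ alone. They depend on the filling nonetheless, so the index assumptions in the independence theorem of \cite{CFO} cannot be dropped.

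\begin{prop}
For $n\ge4$ there is a contact sphere $Y$ of dimension $2n-1$ with Stein fillings $M$ and $M'$, both diffeomorphic to the ball, such that over $\ZZ/2$
$$RFH_*(Y,M)=0\ne RFH_*(Y,M'),\qquad \dim FH^+_*(M)=1<\dim FH^+_*(M').$$
\end{prop}

\demo In the previous proof we can arrange that $FH_*(M)=0$ and that $FH_*(M')$ has more than four idempotents, hence dimension at least $3$. By \cite{R}, Rabinowitz Floer homology vanishes if and only if $FH_*$ does. The second claim follows from the exact triangle relating $H_*(M,\partial M)$, $FH_*(M)$ and $FH_*^+(M)$, whose first term is one-dimensional for a ball.
\fin

\subsection{Coefficients and products}
The fillings can also be told apart by the characteristic of the field. By the K\"unneth formula this difference survives in products.

\begin{prop}
Let $n\ge5$ and let $P_1,\dots,P_k$ be finite sets of primes. There are Stein fillings $M_1,\dots,M_k$ of one contact manifold, all diffeomorphic to the disc cotangent bundle of $S^n$, with the following property. For every prime $p$ and every Liouville domain $N$ with $FH_*(N;\FF_p)\ne0$, including a point, the product $M_i\times N$ satisfies the SAWC over $\FF_p$ if and only if $p\in P_i$.
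\end{prop}

\demo Lazarev and Sylvan \cite{LS} construct Weinstein domains $V_i$, almost symplectomorphic to the disc cotangent bundle of $S^n$, such that $\W(V_i;\FF_p)$ is zero for $p\in P_i$ and is equivalent to $\W(T^*S^n;\FF_p)\ne0$ otherwise. By (F5), $FH_*(V_i;\FF_p)=0$ exactly when $p\in P_i$. Apply Theorem A to the $V_i$, and then the K\"unneth formula \cite{O} to $M_i\times N$.
\fin

\end{document}
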